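\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\Rm}{\mathbf{R}}
\newcommand{\Ric}{\mathbf{Ric}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\la}{\lambda}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
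\newcommand{\n}[1]{\Vert #1\Vert}

\begin{document}
\title[Uniqueness for the Einstein Equations]{Unconditional Uniqueness for the Einstein Vacuum Equations with $L^{2}$ Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a four-dimensional vacuum spacetime with locally square integrable curvature is determined by its Cauchy data, up to isometry, near the initial hypersurface. The metric is only assumed to lie in $W^{1,p}_{\rm loc}$ for some $p>4$. No gauge condition, smallness, maximality or dispersive bound is required. In particular, local geometric uniqueness holds unconditionally in $H^{2}$, the regularity of the bounded $L^{2}$ curvature theorem of Klainerman, Rodnianski and Szeftel. For small maximal data we also obtain a Lipschitz bound for the difference of two developments. The proof compares a rough solution with a smooth one in $L^{4}$. It rests on a retarded gauge which loses no derivatives, and on an $L^{4/3}\to L^{4}$ Strichartz estimate for tensors on backgrounds controlled only at the level of $L^{2}$ curvature.
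\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
We consider the Einstein vacuum equations
\begin{equation}\label{EVE}
\Ric(\g)=0
\end{equation}
for a time-oriented Lorentzian metric $\g$ on a smooth four-manifold $M$. The Cauchy data on a smooth spacelike hypersurface $\Sigma\subset M$ are the induced metric $g$ and the second fundamental form $k$. They are subject to the constraint equations
\begin{equation}\label{constraints}
\dv k=d\tr k,\qquad \operatorname{Scal}(g)=|k|^{2}-(\tr k)^{2},
\end{equation}
and are called maximal if $\tr k=0$.

In coordinates, \eqref{EVE} is invariant under the dilation $\g_{\al\be}(z)\mapsto\g_{\al\be}(\la z)$. This preserves the $\dot H^{3/2}\times\dot H^{1/2}$ norm of the data and the space-time $L^{2}$ norm of the Riemann tensor $\Rm$.

The bounded $L^{2}$ curvature theorem of Klainerman, Rodnianski and Szeftel \cite{KRS,Sz1,Sz2} controls the time of existence of a smooth solution by the $H^{2}\times H^{1}$ norm of its maximal data. It is a continuation theorem. It does not estimate the difference of two solutions, and it leaves open whether a solution of this regularity is determined by its data. We answer this question in the class
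\begin{equation}\label{class}
\g\in W^{1,p}_{\rm loc}(M),\qquad \Rm(\g)\in L^{2}_{\rm loc}(M),
\end{equation}
where $p>4$. Since the class grows as $p$ decreases, we fix $4<p\leq6$ throughout. Such metrics have well-defined Cauchy data on every smooth spacelike hypersurface (Section \ref{sec:data}).

\begin{theorem}\label{thm:main}
Let $(M_{1},\g_{1})$ and $(M_{2},\g_{2})$ be solutions of \eqref{EVE} in the class \eqref{class}. Suppose that $\Sigma$ is embedded in both as a spacelike hypersurface, with the same Cauchy data. Then there is a $W^{2,p}_{\rm loc}$ diffeomorphism $\Phi$ between neighborhoods of $\Sigma$ in $M_{1}$ and $M_{2}$ which is the identity on $\Sigma$, preserves the time orientation, and satisfies $\Phi^{*}\g_{2}=\g_{1}$. The germ of $\Phi$ along $\Sigma$ is unique.
\end{theorem}

\begin{remark}
The class \eqref{class} contains every vacuum metric with spacelike time slices for which
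\[
\g\in L^{\infty}_{t}H^{2}_{x,\rm loc},\qquad \pa_{t}\g\in L^{\infty}_{t}H^{1}_{x,\rm loc}.
\]
Indeed, $\pa\g\in L^{6}_{\rm loc}$, the only second time derivatives occurring in $\Rm$ are the $\pa_{t}^{2}\g_{ij}$, and these lie in $L^{2}_{\rm loc}$ by the equations $\Ric_{ij}=0$. Theorem \ref{thm:main} therefore gives unconditional uniqueness in $H^{s}$ for all $s\geq2$, including the endpoint. The curvature hypothesis in \eqref{class} is weaker still, and is scale invariant.
\end{remark}

The proof is quantitative. Let $\m$ and $\delta$ be the Minkowski and Euclidean metrics, and put
\[
Q_{r}=(-r,r)\times B_{r},\qquad \Omega=\{t>0,\ 2t+|x|<\tfrac12\}.
\]
We call $\g$ \emph{$\ve$-flat} on $U$ if $\n{\g-\m}_{W^{1,p}(U)}+\n{\Rm(\g)}_{L^{2}(U)}\leq\ve$. By \emph{$\ve$-small maximal data} we mean a maximal solution of \eqref{constraints} on $B_{1}$ with $\n{g-\delta}_{H^{2}(B_{1})}+\n{k}_{H^{1}(B_{1})}\leq\ve$.

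\begin{theorem}\label{thm:stab}
The following holds for $\ve>0$ small enough.

\textup{(a)} All $\ve$-small maximal data are induced by an $O(\ve)$-flat vacuum metric on $Q_{1}$.

\textup{(b)} Let $\g_{1},\g_{2}$ be $\ve$-flat vacuum metrics on $Q_{1}$ which induce $\ve$-small maximal data $(g_{i},k_{i})$. There are maps $\Phi_{i}:\Omega\to Q_{1}$, equal to the identity on $\{t=0\}$, with $\n{\Phi_{i}-\id}_{W^{2,p}}\lesssim\ve$ and
\[
\n{\Phi_{1}^{*}\g_{1}-\Phi_{2}^{*}\g_{2}}_{L^{4}(\Omega)}\lesssim\n{g_{1}-g_{2}}_{H^{3/2}(B_{1})}+\n{k_{1}-k_{2}}_{H^{1/2}(B_{1})}.
\]
\end{theorem}

Part (a) follows by compactness from \cite{KRS} and Czimek's extension theorem \cite{Cz1}; compare \cite{Cz2}. The new assertion is (b). We also obtain a regularity statement for weak solutions.

\begin{corollary}\label{cor}
Near each point, in suitable $W^{2,p}$ coordinates, a vacuum metric in the class \eqref{class} is a uniform limit of smooth vacuum metrics and has curvature in $L^{\infty}_{t}L^{2}_{x}$.
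\end{corollary}

These results are local. We do not construct maximal developments, and we make no existence claim for non-maximal data.

Following Kato \cite{Kat}, uniqueness is called unconditional when it holds without the auxiliary bounds used to construct solutions. For \eqref{EVE} the choice of gauge is one more such auxiliary condition. Geometric uniqueness of smooth solutions is due to Choquet-Bruhat \cite{CB}. The energy method gives existence in $H^{s}$ for $s>5/2$ \cite{HKM}. The original uniqueness proof needed one more derivative, a loss removed by Planchon and Rodnianski \cite{PR}; see also \cite{Chr}. The range $s>2$ was reached in wave coordinates by Klainerman and Rodnianski \cite{KR} and by Smith and Tataru \cite{ST}, and in an elliptic gauge by Wang \cite{Wan}. The uniqueness statement in \cite{ST} concerns solutions of the reduced equations with $\pa\g\in L^{2}_{t}L^{\infty}_{x}$. Luk and Rodnianski \cite{LR} treat rougher metrics which have additional regularity along the spheres of a double null foliation.

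The classical proof puts both solutions in wave coordinates and estimates the energy of their difference. At $s=2$ both steps break down. The metric may leave $H^{2}$ in wave coordinates, as Ettinger and Lindblad showed \cite{EL}, and the energy estimate calls for the false endpoint Strichartz estimate in $L^{2}_{t}L^{\infty}_{x}$.

\vspace{1em}
\noindent\textbf{New Ingredients and Plan of the Proof}.
We never solve a wave equation on the rough spacetime. We compare a rough solution $\g'$ with a smooth solution $\g$ from \cite{KRS} whose data are nearby. The difference $h=\g'-\g$ solves the linearized equations on $\g$, with a source of the form $h\,\pa^{2}h+(\pa h)^{2}$. By the H\"older and Gagliardo--Nirenberg inequalities,
\begin{equation}\label{intro:GN}
\n{h\,\pa^{2}h}_{L^{4/3}}+\n{(\pa h)^{2}}_{L^{4/3}}\lesssim\n{h}_{H^{2}}\n{h}_{L^{4}},
\end{equation}
where all norms are taken in space-time. Thus $\g'$ enters only through a Sobolev norm, and all dispersion comes from the smooth background. Estimating differences below the regularity of the solutions is a familiar device; see \cite{Pla} for unconditional uniqueness and \cite{AIT} for a quasilinear wave equation. Here it requires three ingredients.

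The first is a gauge in which $h\in H^{2}$ and which respects domains of dependence. In Section \ref{sec:gauge} we impose $Kh=0$, where $K$ is a left inverse of the flat Killing operator with kernel supported in a future cone. Integral formulas of this type go back to Calder\'on \cite{Cal} and Reshetnyak \cite{Res}, and were applied to the constraint equations by Mao and Tao \cite{MT}. The wave gauge is used only for the linearized equations, where its loss of regularity is harmless.

The second is the construction, in Section \ref{sec:disc}, of a maximal disc with $H^{2}\times H^{1}$ data slightly to the past of any given point. It removes all assumptions on the data on $\Sigma$.

The third is an $L^{4/3}\to L^{4}$ estimate for the wave operator on tensors. We use it in Section \ref{sec:diff} to exploit \eqref{intro:GN}, and prove it in Section \ref{sec:str}. The linear theory of \cite{KRS,Sz2}, which we take as given, concerns scalar waves with at least one derivative in $L^{2}$, whereas we need tensors with half a derivative. We descend by commuting the wave operator with a divergence. The commutator is controlled because the curvature of a vacuum metric is divergence free.

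The main results are proved in Section \ref{sec:main}. Two auxiliary constructions are placed in the appendices.

\vspace{1em}
\noindent\textbf{Notation}.
Greek indices run from $0$ to $3$ and Latin indices from $1$ to $3$. The symbol $\pa$ stands for all coordinate derivatives, $D$ for the connection of $\g$, $\Ga$ for its Christoffel symbols, and $\Box=D^{\al}D_{\al}$. We write $a*b$ for a linear combination of products of components. Implicit constants depend only on $p$ and on fixed cutoff functions. The number $\ve$ is always small, and statements proved for $\ve$ are applied with $C\ve$ without comment. A \emph{small diffeomorphism} is a map with $\n{\Phi-\id}_{W^{2,p}}\lesssim\ve$. To \emph{cut off} $\g$ means to replace it by $\m+\eta(\g-\m)$ with $\eta\in C_{c}^{\infty}$.

\section{A Retarded Gauge}\label{sec:gauge}
\subsection{Cauchy Data and Gluing}\label{sec:data}
For a symmetric tensor $h$ on an open subset of $\R^{4}$, let
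\[
\ga_{\al\mu\nu}(h)=\tfrac12(\pa_{\mu}h_{\al\nu}+\pa_{\nu}h_{\al\mu}-\pa_{\al}h_{\mu\nu}),\qquad
\rho_{\al\be\mu\nu}(h)=\pa_{\mu}\ga_{\al\nu\be}(h)-\pa_{\nu}\ga_{\al\mu\be}(h).
\]
The tensor $\rho(h)$ has the symmetries of a curvature tensor, and
\begin{equation}\label{Riem}
\Rm_{\al\be\mu\nu}(\g)=\rho_{\al\be\mu\nu}(\g)+\g^{-1}*\pa\g*\pa\g.
\end{equation}
As $p>4$, condition \eqref{class} says that $\g$ belongs locally to the linear space $\cR$ with norm
\[
\n{h}_{\cR}=\n{h}_{W^{1,p}}+\n{\rho(h)}_{L^{2}}.
\]
On a fixed cylinder, $O(\ve)$-flatness is equivalent to $\n{\g-\m}_{\cR}\lesssim\ve$. Multiplication by a cutoff is bounded on $\cR$, and mollifications converge in $\cR_{\rm loc}$. By approximation, the curvature transforms as a tensor under $W^{2,p}$ diffeomorphisms, and $(\Phi,\g)\mapsto\Phi^{*}\g$ is continuous with values in $\cR_{\rm loc}$. In particular, small diffeomorphisms preserve $O(\ve)$-flatness.

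For $a\in W^{1,p}$ and $h\in\cR$ we have
\begin{equation}\label{trace}
\pa_{t}(a\ga_{\al ij})=\pa_{i}(a\ga_{\al0j})+a\rho_{\al j0i}+\pa a*\ga\in L^{2}_{t}H^{-1}_{x}\quad\text{locally}.
\end{equation}
Hence $a\ga_{\al ij}(h)$ has a trace on $\{t=0\}$, which depends continuously on $(a,h)$. This trace vanishes if $a|_{t=0}=0$, since $a$ is then a limit of functions vanishing near $\{t=0\}$. If $T$ is the future unit normal to the time slices, we define
\[
k_{ij}=T^{\al}\ga_{\al ij}(\g)|_{t=0}.
\]
This is the continuous extension of the usual definition. By approximation it is invariant under $W^{2,p}$ diffeomorphisms that preserve the slice.

We call $\g$ \emph{normalized} if $T=\pa_{t}$ on $\{t=0\}$. In that case $k_{ij}=\ga_{0ij}(\g)|_{t=0}$.

\begin{lemma}\label{lem:glue}
\textup{(a)} If $\g$ is $\ve$-flat on $Q_{r}$, $1\leq r\leq10$, there is a small diffeomorphism $\Psi$ of $\R^{4}$, equal to the identity on $\{t=0\}$, such that $\Psi^{*}\g$ is normalized.

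\textup{(b)} Let $\g,\g'\in\cR$ be normalized, with the same Cauchy data. The metric equal to $\g$ for $t<0$ and to $\g'$ for $t>0$ lies in $\cR$. Its curvature is that of $\g$ for $t<0$ and that of $\g'$ for $t>0$.
\end{lemma}
\begin{proof}
(a) The trace of $T-\pa_{t}$ is $O(\ve)$ in $W^{1-1/p,p}$. The trace theorem gives $X$ with $\n{X}_{W^{2,p}(\R^{4})}\lesssim\ve$, $X|_{t=0}=0$, and $\pa_{t}X=T-\pa_{t}$ on $\{0\}\times B_{r}$. Take $\Psi=\id+X$.

(b) For $h=\g'-\g$, the traces of $h$ and of $\ga_{0ij}(h)$ vanish. Hence $1_{t>0}h\in W^{1,p}$ and $\ga(1_{t>0}h)=1_{t>0}\ga(h)$. The components $\rho_{\al\be ij}$ contain only spatial derivatives of $\ga$. Up to symmetries the remaining ones are $\rho_{0j0i}=\pa_{t}\ga_{0ij}-\pa_{i}\ga_{00j}$. Therefore $\rho(1_{t>0}h)=1_{t>0}\rho(h)$.
\end{proof}

\subsection{A Retarded Inverse of the Killing Operator}
Let $(SX)_{\al\be}=\pa_{\al}X_{\be}+\pa_{\be}X_{\al}$. For $v\in\R^{3}$ write $V=(1,v)$. Choose $\chi_{\al}\in C_{c}^{\infty}(B_{1/2})$ with $\int\chi_{\al}(v)V^{\be}dv=\delta_{\al}^{\be}$. For $h$ vanishing on $\{t\leq-10\}$, define
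\begin{equation}\label{K}
(Kh)_{\al}(z)=\frac12\int\!\!\int_{0}^{\infty}\chi_{\al}(v)\,V^{\mu}V^{\nu}h_{\mu\nu}(z-sV)\,ds\,dv.
\end{equation}
An open set $P\subset\{t<10\}$ is a \emph{past set} if $P-sV\subset P$ whenever $s\geq0$ and $|v|\leq2$. The values of $Kh$ on a past set depend only on the values of $h$ there.

\begin{lemma}\label{lem:K}
For tensors vanishing on $\{t\leq-10\}$, the following holds on every past set, with uniform constants.

\textup{(a)} $K$ maps $L^{r}$ to $W^{1,r}$ for $r\in\{2,4,p\}$. It maps $L^{4}$ to $L^{12}$ and $L^{p}$ to $L^{\infty}$.

\textup{(b)} $KSX=X$.

\textup{(c)} If $h\in W^{1,p}$ and $Kh=0$, then $\n{h}_{H^{2}}\lesssim\n{\rho(h)}_{L^{2}}$.
\end{lemma}
\begin{proof}
(a) $K$ is a convolution with kernels $1_{t>0}t^{-3}a(x/t)$, $a\in C_{c}^{\infty}$. These are homogeneous of degree $-3$ and smooth away from the origin. On $\{t<10\}$ nothing changes if we truncate them smoothly in the region $t>20$. The truncated convolution is a Fourier multiplier whose symbol has order $-1$, so it maps $L^{r}(\R^{4})$ to $W^{1,r}(\R^{4})$. Apply this and the Sobolev inequality to $1_{P}h$.

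(b) We have $\frac12(SX)(V,V)=\pa_{V}(X_{\be}V^{\be})$. The integral in $s$ gives $X_{\be}(z)V^{\be}$, and the integral in $v$ gives $X_{\al}(z)$.

(c) Writing an index $V$ for contraction with $V$, the definitions give
\[
\tfrac12\pa_{\mu}\pa_{\nu}h_{VV}=\pa_{V}\ga_{V\mu\nu}-\rho_{\mu V\nu V}.
\]
Hence, in the sense of distributions,
\[
\pa_{\mu}\pa_{\nu}(Kh)_{\al}=\ga_{\al\mu\nu}(h)-\int\!\!\int_{0}^{\infty}\chi_{\al}(v)\rho_{\mu V\nu V}(z-sV)\,ds\,dv.
\]
The last operator has the form treated in (a). If $Kh=0$, it follows that $\n{\ga(h)}_{H^{1}}\lesssim\n{\rho(h)}_{L^{2}}$. Finally $\pa_{\mu}h_{\al\nu}=\ga_{\al\mu\nu}+\ga_{\nu\mu\al}$, and $h$ is recovered by integration in $t$.
\end{proof}

\subsection{Gauge Fixing}
In this subsection indices are lowered with $\m$.

\begin{proposition}\label{prop:gauge}
Let $\g,\g'$ be $\ve$-flat on $\R^{4}$ and equal to $\m$ outside $Q_{9}$. Suppose that $\g=\g'$ for $t\leq t_{0}$, where $-9\leq t_{0}\leq0$. There is a small diffeomorphism $\Theta$, defined on $\{t<10\}$ and equal to the identity for $t\leq t_{0}$, such that $h=\Theta^{*}\g'-\g$ satisfies
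\[
Kh=0,\qquad\n{h}_{W^{1,p}(Q_{9})}+\n{h}_{H^{2}(Q_{9})}\lesssim\ve.
\]
\end{proposition}
\begin{proof}
Write $\Theta=\id+X$. By Lemma \ref{lem:K}(b), $Kh=0$ is equivalent to $X=-KF(X)$, where
\[
F(X)=h-SX=\Theta^{*}(\g'-\m)-(\g-\m)+\pa X*\pa X.
\]
Consider the set of $X$ on $\{t<10\}$ which vanish for $t\leq t_{0}$ and satisfy $\n{X}_{W^{2,p}}\leq C_{0}\ve$. It is complete for the $W^{1,p}$ distance. For such $X$, the tensor $F(X)$ vanishes for $t\leq t_{0}$, and $\n{F(X)}_{W^{1,p}}\lesssim\ve+C_{0}^{2}\ve^{2}$ because $W^{1,p}$ is an algebra. Since $K$ commutes with derivatives, $X\mapsto-KF(X)$ preserves the set if $C_{0}$ is large and $\ve$ is small.

All the maps $\id+(1-s)X+sY$, $0\leq s\leq1$, are uniformly bi-Lipschitz. Hence
\begin{equation}\label{comp}
\n{\g'\circ(\id+X)-\g'\circ(\id+Y)}_{L^{p}}\lesssim\n{\pa\g'}_{L^{p}}\n{X-Y}_{L^{\infty}}.
\end{equation}
It follows that $\n{F(X)-F(Y)}_{L^{p}}\lesssim\ve\n{X-Y}_{W^{1,p}}$, and we obtain a fixed point. The metric $\Theta^{*}\g'$ is $O(\ve)$-flat on fixed bounded sets. Lemma \ref{lem:K}(c) on the past set $\{t<10,\ 2t+|x|<30\}$ gives the $H^{2}$ bound.
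\end{proof}

With $\g=\m$ and $t_{0}=-9$, this provides coordinates in which a metric of class \eqref{class} is $H^{2}$. For a gain of regularity from curvature bounds by an elliptic method, see \cite{RT}.

\begin{lemma}\label{lem:rigid}
Let $\g$ be $\ve$-flat on $\R^{4}$, and let $P$ be a past set with $P\cap\{t>0\}$ bounded. Let $X$ be Lipschitz on $\R^{4}$, with $|\pa X|\leq\ve$ and $X=0$ for $t\leq0$. If $(\id+X)^{*}\g=\g$ on $P$, then $X=0$ on $P$.
\end{lemma}
\begin{proof}
On $P$ we have $SX=\g-\g\circ(\id+X)+O(\ve|\pa X|)$. Lemma \ref{lem:K} and the argument for \eqref{comp} give
\[
\n{X}_{L^{\infty}(P)}+\n{\pa X}_{L^{p}(P)}\lesssim\n{SX}_{L^{p}(P)}\lesssim\ve\big(\n{X}_{L^{\infty}(P)}+\n{\pa X}_{L^{p}(P)}\big).\qedhere
\]
\end{proof}
By Lipschitz extension, the lemma also applies when $X$ is given only on a cone $\{t>0,\ 2t+|x|<r\}$ containing $P\cap\{t>0\}$, and vanishes on its base.

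\section{Maximal Discs}\label{sec:disc}
\begin{proposition}\label{prop:disc}
Let $\g$ be an $\ve$-flat vacuum metric on $Q_{9}$. There are $\tau\in[-\frac18,-\frac1{16}]$ and $\Xi:Q_{1}\to Q_{9}$ with $\n{\Xi-\id-(\tau,0)}_{W^{2,p}}\lesssim\ve$, such that $\Xi^{*}\g$ induces $O(\ve)$-small maximal data on $\{t=0\}$.
\end{proposition}
\begin{proof}
After cutting off and applying Proposition \ref{prop:gauge}, we may assume that $\g$ is vacuum on $Q_{5}$ and $\n{\g-\m}_{H^{2}\cap W^{1,p}(Q_{5})}\lesssim\ve$. Let $\g_{\ell}$ be mollifications of $\g$. On $Q_{4}$ they converge in $H^{2}\cap W^{1,p}$, and $\Ric(\g_{\ell})\to0$ in $L^{2}$.

\emph{Step 1. A family of maximal graphs.}
Put $q=1+p/2>3$ and $u^{*}(x)=\sup_{|t|\leq1}|u(t,x)|$. A function $u\in H^{1}$ is continuous on almost every vertical line, and
\begin{equation}\label{max}
\n{u^{*}}_{L^{q}(B_{3})}^{q}\lesssim\int_{Q_{3}}|u|^{q-1}(|u|+|\pa_{t}u|)\lesssim\n{u}_{L^{p}}^{p/2}\n{u}_{H^{1}}.
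\end{equation}
Thus $\n{(\pa\g)^{*}}_{L^{q}}\lesssim\ve$, and $(\pa\g_{\ell}-\pa\g)^{*}\to0$ in $L^{q}$.

For a graph $t=f(x)$, let $Z_{i}=\pa_{i}+\pa_{i}f\,\pa_{t}$, $g_{ij}=\g(Z_{i},Z_{j})$ and $\psi_{\al}=\pa_{\al}(t-f)$. The graph is maximal if and only if
\begin{equation}\label{H}
\cH(f):=g^{ij}\big(\pa_{i}\pa_{j}f+\Ga^{\al}_{\mu\nu}Z_{i}^{\mu}Z_{j}^{\nu}\psi_{\al}\big)=0,
\end{equation}
where $\g$ and $\Ga$ are evaluated at $(f(x),x)$. Given $|\tau|\leq\frac12$, consider the set of $f$ with $f=\tau$ on $\pa B_{3}$ and $\n{f-\tau}_{W^{2,q}(B_{3})}\leq C_{0}\ve$. It is convex and compact in $C^{1}$. Freeze $f$ everywhere in \eqref{H} except in $\pa_{i}\pa_{j}f$, and solve the resulting Dirichlet problem. Since $g^{ij}=\delta^{ij}+O(\ve)$ and the source is $O(\ve)$ in $L^{q}$, this maps the set to itself for $C_{0}$ large. The map is continuous by \eqref{max} and dominated convergence. Schauder's theorem gives a solution $f_{\tau}$ of \eqref{H} in this set.

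\emph{Step 2. The graphs form a foliation.} We claim that
\begin{equation}\label{sep}
\n{f_{\tau}-f_{\tau'}-(\tau-\tau')}_{L^{\infty}}\lesssim\ve|\tau-\tau'|.
\end{equation}
First let the metric be smooth, and put $\Lambda=|\pa^{2}f|+(\pa\g)^{*}$. The linearization of \eqref{H} is
\[
\cH'(f)w=g^{ij}\pa_{i}\pa_{j}w+O(\Lambda)\pa w+O(\Lambda^{2})w+w\,g^{ij}(\pa_{t}\Ga^{\al}_{\mu\nu})Z_{i}^{\mu}Z_{j}^{\nu}\psi_{\al}.
\]
In the last term we use
\[
(\pa_{t}\Ga^{\al}_{\mu\nu})Z_{i}^{\mu}=Z_{i}(\Ga^{\al}_{0\nu})+\Rm^{\al}{}_{\nu0\mu}Z_{i}^{\mu}+O(|\Ga|^{2}).
\]
Here $Z_{i}(\Ga^{\al}_{0\nu})$ is the $x^{i}$ derivative of $\Ga^{\al}_{0\nu}(f(x),x)$. Moreover $g^{ij}Z_{i}^{\mu}Z_{j}^{\nu}-\g^{\mu\nu}$ is a multiple of $\psi^{\mu}\psi^{\nu}$, so the curvature term contracts to the Ricci tensor. Therefore
\begin{equation}\label{lin}
\cH'(f)w=\pa_{i}(g^{ij}\pa_{j}w+b^{i}w)+c^{i}\pa_{i}w+c^{0}w+\Ric^{\al}{}_{0}\psi_{\al}w,
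\end{equation}
with $|b^{i}|+|c^{i}|\lesssim\Lambda$ and $|c^{0}|\lesssim\Lambda^{2}$.

Apply \eqref{lin} to $\g_{\ell}$, with $w=f_{\tau}-f_{\tau'}$ and $f=f_{\tau'}+sw$, and integrate over $0\leq s\leq1$. The left side tends to zero in $L^{q}$ as $\ell\to\infty$. By the change of variables $t=f_{\tau'}+sw$, the Ricci term is bounded in $L^{1}(B_{3})$ by $C\n{\Ric(\g_{\ell})}_{L^{1}(Q_{3})}\to0$. Taking weak limits of the averaged coefficients, we get
\[
\pa_{i}(a^{ij}\pa_{j}w+b^{i}w)+c^{i}\pa_{i}w+c^{0}w=0,
\]
where $\n{a^{ij}-\delta^{ij}}_{L^{\infty}}+\n{b^{i}}_{L^{q}}+\n{c^{i}}_{L^{q}}+\n{c^{0}}_{L^{q/2}}\lesssim\ve$. As $q>3$, we have $W^{1,q}\subset L^{\infty}$ and $L^{q/2}\subset W^{-1,q}$ on $B_{3}$. The $W^{1,q}$ estimate for the Dirichlet Laplacian gives $\n{w-(\tau-\tau')}_{W^{1,q}}\lesssim\ve\n{w}_{W^{1,q}}$, and \eqref{sep} follows.

\emph{Step 3. A good leaf.}
After passing to a subsequence,
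\[
F=|\pa^{2}\g|^{2}+\sum_{\ell}\big(|\pa^{2}(\g_{\ell}-\g)|^{2}+|\Ric(\g_{\ell})|^{2}\big)
\]
satisfies $\n{F}_{L^{1}(Q_{3})}\lesssim\ve^{2}$. By \eqref{sep} and Fubini's theorem, there is $\tau\in[-\frac18,-\frac1{16}]$ such that $f=f_{\tau}$ satisfies $\int_{B_{3}}F(f(x),x)dx\lesssim\ve^{2}$. Then $(\pa\g_{\ell})(f(x),x)$ converges in $H^{1}(B_{3})$ to $(\pa\g)(f(x),x)$, which is $O(\ve)$ in $H^{1}\subset L^{6}$. Interior estimates for \eqref{H} give $\n{f-\tau}_{W^{2,6}(B_{5/2})}\lesssim\ve$. The coefficients $g^{ij}$ are now in $W^{1,6}$ and the source is in $H^{1}$, so $\n{f-\tau}_{H^{3}(B_{2})}\lesssim\ve$.

Set $\Xi(t,x)=(t+f(x),x)$. Define $\Xi_{\ell}$ in the same way from smooth functions which converge to $f$ in $H^{3}(B_{2})$ sufficiently fast. Then $\Xi_{\ell}^{*}\g_{\ell}\to\Xi^{*}\g$ in $\cR(Q_{1})$. The Cauchy data of $\Xi_{\ell}^{*}\g_{\ell}$ converge in $H^{2}\times H^{1}(B_{1})$ to a limit at distance $O(\ve)$ from $(\delta,0)$, and their Ricci tensors tend to zero in $L^{2}$ of the slice. By the Gauss--Codazzi equations the limit satisfies \eqref{constraints}. It is maximal by \eqref{H}.
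\end{proof}

\section{Difference Estimates}\label{sec:diff}
\subsection{Smooth Backgrounds}
On $\R^{3}$ let $\n{u}_{H^{s}_{\be}}=\sum_{j\leq s}\n{\langle x\rangle^{j-\be-3/2}\pa^{j}u}_{L^{2}}$. We use the small data form of the bounded $L^{2}$ curvature theorem, in both time directions.

\begin{theorem}[{\cite[Section 2]{KRS}}]\label{thm:KRS}
Let $(g,k)$ be a smooth maximal solution of \eqref{constraints} on $\R^{3}$, with $\pa^{j}(g-\delta)=O(|x|^{-1-j})$ and $\pa^{j}k=O(|x|^{-2-j})$ for all $j$, and
\[
\n{g-\delta}_{H^{2}_{-1/2}}+\n{k}_{H^{1}_{-3/2}}\leq\ve.
\]
Its vacuum development contains a smooth asymptotically flat slab $\cM=\bigcup_{|t|\leq1}\Sigma_{t}$, foliated by maximal slices with lapse $n\to1$ at infinity, on which
\begin{equation}\label{KRS}
\n{\Rm}_{L^{\infty}_{t}L^{2}(\Sigma_{t})}+\n{k}_{L^{\infty}_{t}L^{2}(\Sigma_{t})}+\n{\nabla k}_{L^{\infty}_{t}L^{2}(\Sigma_{t})}\lesssim\ve.
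\end{equation}
\end{theorem}

We call such an $(\cM,\g)$ a \emph{background}. The next two lemmas are proved in the appendices.

\begin{lemma}\label{lem:coord}
A background has smooth coordinates $(t,x)\in[-1,1]\times\R^{3}$, extending the given ones on $\Sigma_{0}$, in which $\n{\g-\m}_{L^{\infty}}+\n{\pa\g}_{L^{\infty}_{t}L^{6}_{x}}\lesssim\ve$.
\end{lemma}

\begin{lemma}\label{lem:approx}
All $\ve$-small maximal data are limits in $H^{2}\times H^{1}(B_{1})$ of data that satisfy the hypotheses of Theorem \ref{thm:KRS} with $C\ve$ in place of $\ve$.
\end{lemma}

We always use these coordinates, so a background is $O(\ve)$-flat on $Q_{1}$. Let $G^{+}$ and $G^{-}$ be the retarded and advanced inverses of $\Box$ on tensors. The coordinate speed of light is less than $2$. Hence $G^{+}F$ on a past set depends only on $F$ there. The following estimate is proved in Section \ref{sec:str}.

\begin{proposition}\label{prop:str}
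Let $U=(-\frac14,\frac14)\times B_{1}$. On every background, and for every $2$-tensor $F$ vanishing outside $U$,
\[
\n{G^{+}F}_{L^{4}(U)}\lesssim\n{F}_{L^{4/3}(U)}.
\]
\end{proposition}

\subsection{The Linearized Equations}
Let $L$ be the linearization of $\Ric$ at a background $\g$, and let $P=\{2t+|x|<\frac12\}$. Then $P$ is a past set and $\Omega=P\cap\{t>0\}\subset U$.

\begin{proposition}\label{prop:linear}
If $h\in H^{2}(P)$ vanishes for $t\leq0$ and $Kh=0$ on $P$, then
\[
\n{h}_{L^{4}(\Omega)}\lesssim\n{Lh}_{L^{4/3}(\Omega)}.
\]
\end{proposition}
\begin{proof}
Convolution with a mollifier supported in $\{|x|<t\}$ preserves the hypotheses. We may therefore assume that $h$ is smooth up to the boundary of $P$. With $\omega(h)=\dv h-\frac12d\tr h$, we have on a vacuum background
\[
2(Lh)_{\al\be}=-\Box h_{\al\be}-2\Rm_{\al\mu\be\nu}h^{\mu\nu}+D_{\al}\omega_{\be}+D_{\be}\omega_{\al},\qquad
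L(\mathcal L_{X}\g)=0,\qquad\omega(\mathcal L_{X}\g)=\Box X.
\]
Let $X$ be the one-form which solves $\Box X=\omega(h)$ on $P$ and vanishes for $t\leq0$. Put $\tilde h=h-\mathcal L_{X}\g$. Then $\omega(\tilde h)=0$, so $|\Box\tilde h|\lesssim|Lh|+|\Rm||\tilde h|$. Apply Proposition \ref{prop:str} to $1_{\Omega}\Box\tilde h$. Since $\n{\Rm}_{L^{2}}\lesssim\ve$, the curvature term can be absorbed, and
\[
\n{\tilde h}_{L^{4}(\Omega)}\lesssim\n{Lh}_{L^{4/3}(\Omega)}.
\]
Next apply $K$ to the identity $h=\tilde h+SX+\Ga*X$. This gives $X=-K(\tilde h+\Ga*X)$. By Lemma \ref{lem:K},
\[
\n{\pa X}_{L^{4}(\Omega)}+\n{X}_{L^{12}(\Omega)}\lesssim\n{\tilde h}_{L^{4}(\Omega)}+\n{\Ga}_{L^{6}}\n{X}_{L^{12}(\Omega)}.
\]
The last term is absorbed, and we conclude that $\n{h}_{L^{4}(\Omega)}\lesssim\n{\tilde h}_{L^{4}(\Omega)}$.
\end{proof}

\subsection{Comparison with a Background}
\begin{proposition}\label{prop:compare}
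Let $\g$ be a background with data $(g,k)$. Let $\g'$ be an $\ve$-flat vacuum metric on $Q_{1}$ with $\ve$-small maximal data $(g',k')$. There is a small diffeomorphism $\Phi$ from $\Omega$ into $Q_{1}$, equal to the identity on $\{t=0\}$, with
\[
\n{\Phi^{*}\g'-\g}_{L^{4}(\Omega)}\lesssim d:=\n{g-g'}_{H^{3/2}(B_{1})}+\n{k-k'}_{H^{1/2}(B_{1})}.
\]
\end{proposition}
\begin{proof}
We first correct the data of $\g'$. Extend $\sigma_{0}=g-g'$ and $\sigma_{1}=-2(k-k')$ from $B_{1}$ to $\R^{3}$ by an operator that is bounded on $H^{s}$ for $0\leq s\leq2$. Take $\zeta\in C_{c}^{\infty}(\R)$ equal to $1$ near $0$, and define a tensor $\sigma$ with only spatial components by
\[
\hat\sigma(t,\xi)=\zeta(t\langle\xi\rangle)\big(\hat\sigma_{0}(\xi)+t\hat\sigma_{1}(\xi)\big).
\]
Then $\n{\sigma}_{H^{2}(\R^{4})}\lesssim d\lesssim\ve$. Also $(\sigma,\pa_{t}\sigma)$ is $O(\ve)$ in $L^{\infty}_{t}(H^{2}\times H^{1})$, so $\n{\sigma}_{\cR(Q_{1})}\lesssim\ve$.

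Let $\Psi$ and $\Psi'$ normalize $\g$ and $\g'$, as in Lemma \ref{lem:glue}. The metric $\Psi'^{*}\g'+\sigma$ is normalized and has data $(g,k)$. By \eqref{Riem} and H\"older's inequality, its Ricci tensor is $O(\n{\sigma}_{H^{2}})$ in $L^{4/3}$. Glue its restriction to $\{t>0\}$ to the restriction of $\Psi^{*}\g$ to $\{t<0\}$, and pull back by $\Psi^{-1}$. The result is an $O(\ve)$-flat metric $\hat\g$ on $Q_{9/10}$ with
\[
\hat\g=\g\ \text{ for }t\leq0,\qquad\n{\Ric(\hat\g)}_{L^{4/3}(Q_{9/10})}\lesssim d.
\]

Cut off $\g$ and $\hat\g$ outside $Q_{4/5}$ and apply Proposition \ref{prop:gauge} with $t_{0}=0$. The tensor $h=\Theta^{*}\hat\g-\g$ satisfies the hypotheses of Proposition \ref{prop:linear}, and $\n{h}_{L^{\infty}(\Omega)}+\n{h}_{H^{2}(\Omega)}\lesssim\ve$. Expanding \eqref{Riem}, we find on $\Omega$
\[
|\Ric(\g+h)-Lh|\lesssim|h||\pa^{2}h|+|\pa h|^{2}+|h|^{2}\big(|\rho(\g)|+|\pa\g|^{2}\big).
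\]
On the Lipschitz domain $\Omega$ the Gagliardo--Nirenberg inequality gives $\n{\pa h}_{L^{8/3}}^{2}\lesssim\n{h}_{L^{4}}\n{h}_{H^{2}}$. So the right side is $O(\ve\n{h}_{L^{4}})$ in $L^{4/3}(\Omega)$, and Proposition \ref{prop:linear} yields
\[
\n{h}_{L^{4}(\Omega)}\lesssim d+\ve\n{h}_{L^{4}(\Omega)}.
\]
Thus $\n{h}_{L^{4}(\Omega)}\lesssim d$. Since $\n{\sigma}_{L^{4}}\lesssim d$, the map $\Phi=\Psi'\circ\Psi^{-1}\circ\Theta$ has the required properties.
\end{proof}

\section{Strichartz Estimates for Tensors}\label{sec:str}
This section proves Proposition \ref{prop:str}. For a scalar function $\phi$ on a background, decaying at spatial infinity, let
\[
N(\phi)=\n{\pa\phi}_{L^{2}(\Sigma_{0})}+\n{\Box\phi}_{L^{2}(\cM)}.
\]
We first collect what we use from the proof of the bounded $L^{2}$ curvature theorem.

\begin{theorem}[\cite{KRS,Sz1,Sz2}]\label{thm:input}
A background has an orthonormal frame $e_{\al}$, with $e_{0}$ normal to the slices, whose connection matrices $(A_{\mu})_{\al\be}=\g(D_{e_{\mu}}e_{\be},e_{\al})$ satisfy the Coulomb condition $\sum_{j}e_{j}A_{j}=A*A$. Moreover:

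\textup{(i)} $\n{A_{\mu}}_{L^{\infty}_{t}L^{6}_{x}}+\n{A_{0}}_{L^{2}_{t}L^{\infty}_{x}}+\n{e_{0}A_{0}}_{L^{\infty}_{t}L^{3}_{x}}\lesssim\ve$.

\textup{(ii)} For scalar $\phi$, we have $\n{\pa\phi}_{L^{\infty}_{t}L^{2}_{x}}\lesssim N(\phi)$ and $\n{\sum_{j}A_{j}e_{j}\phi}_{L^{2}(\cM)}\lesssim\ve N(\phi)$.

\textup{(iii)} $A_{j}=A_{j}'+E_{j}$, where the entries satisfy $N(A_{j}')+\n{e_{i}E_{j}}_{L^{\infty}_{t}L^{3}_{x}}\lesssim\ve$.

\textup{(iv)} For $0\leq t\leq1$, a scalar $\phi$ can be written as $\psi+\sum_{l\geq0}\int_{0}^{t}\psi_{l,s}\,ds$, with $\psi_{l,s}=0$ on $\Sigma_{s}$. Each of $\psi$ and $\psi_{l,s}$ is a sum of two integrals
\begin{equation}\label{param}
\int_{S^{2}}\int_{0}^{\infty}e^{i\la u(t,x,\omega)}f(\la\omega)\la^{2}d\la\,d\omega,
\end{equation}
whose densities satisfy $\n{\la f}_{L^{2}}+\sum_{l}\int_{0}^{1}\n{\la f_{l,s}}_{L^{2}}ds\lesssim N(\phi)$. The phases satisfy $|\pa u|\lesssim1$. If a smooth cutoff to $\la\sim2^{j}$, $j\geq0$, and an amplitude $a(t,x,\omega)$ with $|a|\leq1$ are inserted in \eqref{param}, the result has space-time $L^{4}$ norm $\lesssim2^{j/2}\n{f}_{L^{2}(\la\sim2^{j})}$. The same holds for $-1\leq t\leq0$.
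\end{theorem}

Items (i) and (ii) are bootstrap estimates of \cite[Section 5]{KRS}, which are closed in that paper, combined with the energy and flux estimate of \cite[Section 8]{KRS}. Item (iii) is the decomposition $A=\operatorname{curl}B+E$ with the bounds for $E$, $B$ and $\Box(e_{j}B)$ from \cite[Sections 6--8]{KRS}. Item (iv) is the representation formula of \cite[Section 10]{KRS} together with \cite[Proposition 3.1]{Sz2}. The Coulomb condition is imposed slice by slice, so one frame serves for both time directions.

Write $\cB^{s}=B^{s}_{4,2}(\R^{4})$. In this section $H^{s}$ means $H^{s}(\R^{4})$, and $\zeta$ denotes a cutoff in $C_{c}^{\infty}((-1,1)\times\R^{3})$. We have $\cB^{0}\subset L^{4}$, and $L^{3}\subset\cB^{-1/2}$ by Bernstein's inequality.

A bounded function with gradient in $L^{6}(\R^{4})$ is a multiplier of $W^{1,r}$ for $\frac43\leq r\leq4$. By duality and interpolation it is a multiplier of $\cB^{\pm1/2}$, and of $H^{s}$ for $|s|\leq1$. This applies locally to the components of $\g$. It also applies to those of $e_{\al}$, which are bounded and satisfy $|\pa e_{\al}|\lesssim|\Ga|+|A|$. We may therefore measure tensors by either frame or coordinate components. All tensors below have rank at most three.

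\subsection{Estimates at the Energy Level}
\begin{lemma}\label{lem:scalar}
For scalar $\phi$ we have $\n{\zeta\phi}_{\cB^{1/2}}\lesssim N(\phi)$. Moreover $\n{\zeta\Rm}_{\cB^{-1/2}}\lesssim\ve$.
\end{lemma}
\begin{proof}
Split an integral \eqref{param} belonging to $\psi_{l,s}$ into a piece $w_{0}$ with $\la\lesssim1$ and pieces $w_{j}$ with $\la\sim2^{j}$, $j\geq1$. Differentiation produces the amplitude $i\la\,\pa u$. Hence, on $\{t>s\}$,
\[
\n{\zeta w_{j}}_{L^{4}}+2^{-j}\n{\zeta w_{j}}_{W^{1,4}}\lesssim2^{-j/2}c_{j},\qquad\sum_{j}c_{j}^{2}\lesssim\n{\la f_{l,s}}_{L^{2}}^{2}.
\]
For $j=0$ we used the pointwise bound $|w_{0}|+|\pa w_{0}|\lesssim\n{\la f_{l,s}}_{L^{2}}$, which follows from the Cauchy--Schwarz inequality. These bounds control $\zeta\psi_{l,s}$ in $(L^{4},W^{1,4})_{1/2,2}=B^{1/2}_{4,2}$ on $\{t>s\}$. The same argument applies to $\psi$ on $\{t>0\}$.

Since $\frac14<\frac12<\frac54$, functions in $B^{1/2}_{4,2}$ on the two sides of a hyperplane with equal traces glue boundedly to a function in $\cB^{1/2}$; see \cite[Sections 2.9--2.10]{Tri}. We use this first to extend $\zeta\psi_{l,s}$ by zero to $\{t<s\}$. After integrating in $s$ and summing in $l$, we use it again to join the two halves of $\cM$. This proves the first claim.

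In the frame, the structure equation and (i), (iii) give
\[
\Rm_{\al\be ij}=(e_{i}A_{j}'-e_{j}A_{i}')_{\al\be}+O_{L^{\infty}_{t}L^{3}_{x}}(\ve).
\]
The first claim, applied to $A'$, bounds these components locally in $\cB^{-1/2}$. Up to symmetries the remaining ones are $\Rm_{0i0j}$, which equal $\sum_{l}\Rm_{lilj}$ in vacuum.
\end{proof}

\begin{lemma}\label{lem:one}
For tensors $F\in L^{2}$ with compact support in the interior of $\cM$,
\[
\n{G^{\pm}F}_{L^{\infty}_{t}L^{6}_{x}}+\n{\zeta G^{\pm}F}_{\cB^{1/2}}\lesssim\n{F}_{L^{2}}.
\]
\end{lemma}
\begin{proof}
By density assume that $F$ is smooth. Let $\phi$ range over the frame components of $G^{\pm}F$, and let $N$ be the sum of the finite numbers $N(\phi)$. By (i) and (ii), $\n{A^{\mu}e_{\mu}\phi}_{L^{2}}\lesssim\ve N$. The components satisfy a system of scalar equations
\[
\Box\phi=F+A^{\mu}*e_{\mu}\phi+(e_{0}A_{0}+A*A)*\phi,
\]
where we used the Coulomb condition. Hence $\n{\Box\phi}_{L^{2}}\lesssim\n{F}_{L^{2}}+\ve N$.

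Each $\phi$ vanishes near one end of the slab. Apply the energy identity with multiplier $e_{0}$ between that end and $\Sigma_{0}$. As $\tr k=0$, the error terms are $k^{ij}e_{i}\phi\,e_{j}\phi$ and $(e_{i}\log n)\,e_{i}\phi\,e_{0}\phi$. Up to sign, $k_{ij}=(A_{j})_{0i}$ and $e_{i}\log n=(A_{0})_{0i}$. So (i) and (ii) give
\[
\n{\pa\phi}_{L^{2}(\Sigma_{0})}^{2}\lesssim N\n{\Box\phi}_{L^{2}}+\ve N^{2}.
\]
It follows that $N\lesssim\n{F}_{L^{2}}$. Now use (ii), the Sobolev inequality and Lemma \ref{lem:scalar}.
\end{proof}

\subsection{Estimates One Derivative Lower}
\begin{lemma}\label{lem:divcurl}
For a vector field $Z$ and a function $\phi$ on $\R^{4}$,
\[
\n{Z^{\be}\pa_{\be}\phi}_{H^{-1}}\lesssim\big(\n{Z}_{\cB^{-1/2}}+\n{\pa_{\be}Z^{\be}}_{L^{4}_{t}L^{3/2}_{x}}\big)\n{\phi}_{\cB^{1/2}}.
\]
\end{lemma}
\begin{proof}
Use an inhomogeneous Littlewood--Paley decomposition in $\R^{4}$. Put $z_{l}=2^{-l/2}\n{Z_{l}}_{L^{4}}$ and $a_{j}=2^{j/2}\n{\phi_{j}}_{L^{4}}$. We have
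\[
Z^{\be}\pa_{\be}\phi=\sum_{l>j+3}Z^{\be}_{l}\pa_{\be}\phi_{j}+\pa_{\be}\sum_{l\leq j+3}Z^{\be}_{l}\phi_{j}-\sum_{j}(\pa_{\be}Z^{\be})_{\leq j+3}\,\phi_{j}.
\]
A term of the first sum has frequency $\sim2^{l}$, so its $H^{-1}$ norm is $\lesssim2^{(j-l)/2}z_{l}a_{j}$. In the second sum, $\n{Z_{l}\phi_{j}}_{L^{2}}\leq2^{(l-j)/2}z_{l}a_{j}$. Both are summed by Schur's test. For the third sum, Bernstein's inequality in $x$ gives $\n{\phi_{j}}_{L^{4}_{t}L^{6}_{x}}\lesssim2^{-j/4}a_{j}$. It therefore converges in $L^{2}_{t}L^{6/5}_{x}\subset H^{-1}$, with the stated bound.
\end{proof}

Fix $\eta\in C_{c}^{\infty}((-\frac12,\frac12)\times B_{4})$ with $\eta=1$ near $[-\frac14,\frac14]\times\overline{B_{3}}$.

\begin{lemma}\label{lem:zero}
For $2$-tensors, $\n{\eta G^{\pm}(\eta F)}_{\cB^{-1/2}}\lesssim\n{F}_{H^{-1}}$.
\end{lemma}
\begin{proof}
By symmetry we consider $G^{+}$. Let $P_{1}$ be the past set $\{t<\frac12,\ 2t+|x|<10\}$, and fix $\zeta$ equal to $1$ near $\overline{P_{1}}\cap\{t\geq-\frac12\}$. Let $F\in H^{-1}$ be supported in $\operatorname{supp}\zeta\cap\{t\geq-\frac12\}$. We construct $u$, and a tensor $F_{1}$ supported in the same set, such that
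\begin{equation}\label{iter}
G^{+}F=u+G^{+}F_{1}\ \text{ on }P_{1},\qquad\n{\eta u}_{\cB^{-1/2}}\lesssim\n{F}_{H^{-1}},\qquad\n{F_{1}}_{H^{-1}}\lesssim\ve\n{F}_{H^{-1}}.
\end{equation}
Iterating \eqref{iter} proves the lemma. Indeed, the remainders tend to zero as distributions, because the background is smooth.

Normalize $\n{F}_{H^{-1}}=1$. The retarded solution $w$ of $(\pa_{t}+\langle\nabla_{x}\rangle)w=F$ is $O(1)$ in $L^{2}$. Writing $\langle\nabla_{x}\rangle=(1-\Delta_{x})\langle\nabla_{x}\rangle^{-1}$, we obtain $F=\pa_{\al}f^{\al}+f$, with $f^{\al}$ and $f$ bounded in $L^{2}$ and supported in $\{t\geq-\frac12\}$. Regard $(f^{\al})$ as a tensor with one more index, and set
\[
Y^{\al}=\big(G^{+}(\zeta f^{\,\cdot})\big)^{\al},\qquad u=D_{\al}Y^{\al}+G^{+}(\zeta f).
\]
The bound for $\eta u$ follows from Lemma \ref{lem:one}, since $\Ga*Y\in L^{3}$.

Let $\cF_{\be\al}=[D_{\be},D_{\al}]$ be the curvature acting on $2$-tensors. Commuting derivatives and using $\Ric=0$, we get
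\[
\Box D_{\al}Y^{\al}=D_{\al}\Box Y^{\al}+2\cF^{\be}{}_{\al}D_{\be}Y^{\al}+(D^{\be}\cF_{\be\al})Y^{\al}.
\]
The last term vanishes by the contracted Bianchi identity $D^{\be}\Rm_{\be\al\mu\nu}=0$. Thus $\Box u=F-F_{1}$ on $P_{1}$, where
\[
F_{1}=-\zeta\big((D_{\al}-\pa_{\al})f^{\al}+2\cF^{\be}{}_{\al}D_{\be}Y^{\al}\big).
\]
This gives the identity in \eqref{iter}.

The terms of $F_{1}$ containing $\Ga$ are $O(\ve)$ in $L^{2}_{t}L^{3/2}_{x}+L^{2}_{t}L^{6/5}_{x}\subset H^{-1}$, by H\"older's inequality. The others have the form $Z^{\be}\pa_{\be}\phi$. Here $\phi$ is a component of $Y$ times a cutoff, and $Z^{\be}=\zeta\Rm^{\be}{}_{\al}{}^{\mu}{}_{\nu}$ with $\al,\mu,\nu$ fixed. By the Bianchi identity again,
\[
|\pa_{\be}Z^{\be}|\lesssim(|\zeta||\Ga|+|\pa\zeta|)|\Rm|,
\]
which is $O(\ve)$ in $L^{4}_{t}L^{3/2}_{x}$. Lemmas \ref{lem:scalar}, \ref{lem:one} and \ref{lem:divcurl} give $\n{Z^{\be}\pa_{\be}\phi}_{H^{-1}}\lesssim\ve$.
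\end{proof}

\subsection{The Inhomogeneous Estimate}
\begin{proof}[Proof of Proposition \ref{prop:str}]
Interpolating between Lemmas \ref{lem:one} and \ref{lem:zero}, we see that $\eta G^{\pm}\eta$ maps $H^{-1/2}$ to $\cB^{0}\subset L^{4}$. The operators $G^{+}$ and $G^{-}$ are adjoint for the pairing defined by $\g$ and its volume form, whose coefficients are multipliers of these spaces. Hence $G=G^{+}-G^{-}$ satisfies
\begin{equation}\label{half}
\eta G\eta:H^{-1/2}\to L^{4},\qquad\eta G\eta:L^{4/3}\to H^{1/2}.
\end{equation}

Let $F\in C_{c}^{\infty}(U)$ and $u=GF$. Then $\Box u=0$, and $u(t)$ is supported in $\overline{B_{2}}$ for $|t|\leq\frac14$. Let $\kappa(t)$ be smooth, equal to $0$ for $t\leq-\frac18$ and to $1$ for $t\geq\frac18$. We have $\kappa u=G^{+}[\Box,\kappa]u$ and $(1-\kappa)u=-G^{-}[\Box,\kappa]u$. Therefore
\[
\eta u=(\eta G\eta)[\Box,\kappa](\eta G\eta)F.
\]
By Lemma \ref{lem:coord}, the first order operator $[\Box,\kappa]$ maps $H^{1}$ to $L^{2}$ and $L^{2}$ to $H^{-1}$. So it maps $H^{1/2}$ to $H^{-1/2}$, and \eqref{half} gives $\n{GF}_{L^{4}(U)}\lesssim\n{F}_{L^{4/3}}$. Finally $G^{+}F(t)=G(1_{s<t}F)(t)$. Since $\frac43<4$, the Christ--Kiselev lemma \cite{CK} gives the same bound for $G^{+}$. The general case follows by density.
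\end{proof}

\section{Proof of the Main Theorems}\label{sec:main}
\begin{proof}[\textbf{Proof of Theorem \ref{thm:stab}}]
(a) By Lemma \ref{lem:approx}, there are backgrounds $\g^{(\ell)}$ whose data converge to the given data on $B_{1}$. A subsequence converges uniformly on $Q_{1}$, and weakly in $\cR(Q_{1})$, to an $O(\ve)$-flat metric $\g$. By \eqref{trace} the second fundamental forms converge weakly, so $\g$ has the right data.

To see that $\g$ is vacuum near a given point, dilate about that point, cut off, and apply Proposition \ref{prop:gauge} with reference metric $\m$. This gives small diffeomorphisms $\Theta_{\ell}$ for which $\Theta_{\ell}^{*}\g^{(\ell)}$ is bounded in $H^{2}\cap W^{1,p}$. Along a subsequence $\Theta_{\ell}\to\Theta$ in $C^{1}$, and $\Theta_{\ell}^{*}\g^{(\ell)}\to\Theta^{*}\g$ uniformly, strongly in $H^{1}$ and weakly in $H^{2}$. By \eqref{Riem} the limit is vacuum.

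(b) Choose backgrounds $\g^{(\ell)}$ whose data converge to $(g_{1},k_{1})$. Apply Proposition \ref{prop:compare} to the pairs $(\g^{(\ell)},\g_{1})$ and $(\g^{(\ell)},\g_{2})$. We obtain small diffeomorphisms with
\[
\n{\Phi_{1,\ell}^{*}\g_{1}-\Phi_{2,\ell}^{*}\g_{2}}_{L^{4}(\Omega)}\lesssim\n{g_{1}-g_{2}}_{H^{3/2}}+\n{k_{1}-k_{2}}_{H^{1/2}}+o(1).
\]
Along a subsequence they converge in $C^{1}(\overline\Omega)$ and weakly in $W^{2,p}$. Their limits have the required properties.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
Fix a point of $\Sigma$. Choose coordinates centered at it in $M_{1}$ and $M_{2}$, which agree on $\Sigma=\{t=0\}$, such that $t$ increases to the future and $\g_{i}(0)=\m$. After a dilation both metrics are $\ve$-flat on $Q_{10}$. Here we use $p>4$, and the fact that the $L^{2}$ norm of the curvature over a shrinking set tends to zero.

By Lemma \ref{lem:glue} we may assume that both metrics are normalized on $Q_{9}$. Let $\g_{3}$ equal $\g_{1}$ for $t<0$ and $\g_{2}$ for $t>0$. By the same lemma, $\g_{3}$ is an $O(\ve)$-flat vacuum metric.

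Apply Proposition \ref{prop:disc} to $\g_{1}$, and put $\tilde\g_{1}=\Xi^{*}\g_{1}$ and $\tilde\g_{3}=\Xi^{*}\g_{3}$. The set $\Xi^{-1}(\Sigma)$ is a graph $t=t_{*}(x)$, with $\n{t_{*}+\tau}_{C^{1}}\lesssim\ve$ and $\frac1{16}\leq-\tau\leq\frac18$. The two metrics agree below this graph. In particular they induce the same $O(\ve)$-small maximal data on $\{t=0\}$, and Theorem \ref{thm:stab} gives
\[
\Phi_{1}^{*}\tilde\g_{1}=\Phi_{3}^{*}\tilde\g_{3}\quad\text{on }\Omega.
\]
Thus $I=\Phi_{3}\circ\Phi_{1}^{-1}$ is a small diffeomorphism on $\Omega'=\{t>0,\ 2t+|x|<\frac25\}$. It is the identity on the base, and $I^{*}\tilde\g_{3}=\tilde\g_{1}$.

On $\Omega'\cap\{t<t_{*}(x)\}$ this identity reads $I^{*}\tilde\g_{3}=\tilde\g_{3}$. That region is the part of a past set lying in $\{t>0\}$. By Lemma \ref{lem:rigid}, applied after cutting off $\tilde\g_{3}$, we have $I=\id$ there. The point $\Xi^{-1}(0)$ is within $O(\ve)$ of $(-\tau,0)$, so it lies in $\Omega'$. Hence $\Xi\circ I\circ\Xi^{-1}$ is an isometry from $\g_{1}$ to $\g_{3}$ near the origin, equal to the identity for $t\leq0$. Its restriction to $\{t\geq0\}$ is an isometry from $\g_{1}$ to $\g_{2}$.

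Reversing time gives such an isometry on $\{t\leq0\}$. On $\Sigma$ both maps agree with the identity to first order. They therefore glue to a $W^{2,p}$ isometry near the origin.

Two such local isometries differ by an isometry $J$ of $\g_{1}$ which fixes $\Sigma$ pointwise and preserves the time orientation. Then $dJ=\id$ on $\Sigma$, so $|\pa(J-\id)|\leq\ve$ after a dilation. Lemma \ref{lem:rigid}, used in both time directions, shows that $J=\id$ near the origin. The germs constructed at the points of $\Sigma$ are thus unique, and hence compatible. By paracompactness they come from a single map on a neighborhood of $\Sigma$. This map is a local diffeomorphism and embeds $\Sigma$, so it is a diffeomorphism on a smaller neighborhood.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor}}]
After a linear change of coordinates and a dilation, apply Proposition \ref{prop:disc}. The proof of Theorem \ref{thm:stab}(b) gives backgrounds $\g^{(\ell)}$ and a small diffeomorphism $\Phi$ with $\g^{(\ell)}\to(\Xi\circ\Phi)^{*}\g$ in $L^{4}(\Omega)$. The set $\Xi\circ\Phi(\Omega)$ contains the given point. On $\Omega$, the derivatives $\pa\g^{(\ell)}$ are bounded in $L^{\infty}_{t}L^{6}_{x}$ and the tensors $\rho(\g^{(\ell)})$ are bounded in $L^{\infty}_{t}L^{2}_{x}$. So the convergence is uniform and the limit inherits both bounds. Now use \eqref{Riem}.
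\end{proof}

\appendix
\section{Coordinates on a Background}
\begin{proof}[Proof of Lemma \ref{lem:coord}]
Transport the given coordinates $y$ from $\Sigma_{0}$ along $nT$, where $T$ is the unit normal. A dot denotes $\pa_{t}$ at fixed $y$, and in this proof $\pa$ denotes spatial derivatives. For a maximal foliation the volume form is independent of $t$, and
\begin{equation}\label{ADM}
\dot g=-2nk,\qquad\dot k=-\nabla^{2}n+n(\operatorname{Ric}(g)-2k\cdot k),\qquad\Delta_{g}n=n|k|^{2}.
\end{equation}
On $\Sigma_{0}$, the tensor $g-\delta$ is $O(\ve)$ in the algebra $\{w\in L^{6}:\pa w\in H^{1}\}$. A Neumann series gives harmonic functions $x^{a}$ with $\pa(x-y)=O(\ve)$ in this algebra, and hence in $W^{1,6}$. Extend them to $\cM$ by solving
\begin{equation}\label{shift}
\Delta_{g}\dot x^{a}=-2\dv(nk\cdot\nabla x^{a}),\qquad\dot x^{a}\in\dot H^{1}.
\end{equation}
This is a linear ordinary differential equation for $x(t)-x(0)$ in $\dot H^{1}\cap\dot H^{s}$, for every large $s$. It has a smooth solution for $|t|\leq1$, and it preserves the equation $\Delta_{g}x^{a}=0$.

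Let $g^{ab}=g(\nabla x^{a},\nabla x^{b})$, and consider the largest time interval around $0$ on which $|g^{ab}-\delta^{ab}|\leq\ve^{1/2}$. There $x(t,\cdot)$ is a uniformly nondegenerate local diffeomorphism from a complete manifold to $\R^{3}$. It is thus a covering, and so a diffeomorphism. We work in the coordinates $x$, in which the flat Sobolev and Calder\'on--Zygmund estimates apply by perturbation.

By \eqref{KRS} and the Gauss equation, $\n{k}_{L^{2}\cap L^{6}}+\n{\operatorname{Ric}(g)}_{L^{2}}\lesssim\ve$. In harmonic coordinates we have $g^{cd}\pa_{c}\pa_{d}g_{ab}=-2\operatorname{Ric}_{ab}+O(|\pa g|^{2})$. Since $\n{\pa g}_{L^{4}}^{2}\lesssim\n{g-\delta}_{L^{\infty}}\n{\pa^{2}g}_{L^{2}}$, it follows that
\[
\n{\pa g}_{L^{6}}\lesssim\n{\pa^{2}g}_{L^{2}}\lesssim\ve.
\]
The maximum principle gives $0<n\leq1$. Then $\n{\Delta_{g}n}_{L^{6/5}\cap L^{2}}\lesssim\ve$, so $\n{\pa n}_{H^{1}}+\n{n-1}_{W^{1,6}}\lesssim\ve$. By \eqref{ADM}, $\n{\dot k}_{L^{2}}\lesssim\ve$. From \eqref{shift} we get $\n{\pa\dot x}_{L^{2}\cap L^{6}}\lesssim\ve$, and so $\n{\dot x}_{W^{1,6}}\lesssim\ve$. Differentiating in time,
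\begin{align*}
(\Delta_{g}-|k|^{2})\dot n&=-2\dv(nk\cdot\nabla n)+n(|k|^{2})^{\cdot},\\
\Delta_{g}\ddot x^{a}&=-2\nabla_{i}\big(2nk^{ij}\nabla_{j}\dot x^{a}+(nk^{ij})^{\cdot}\,\nabla_{j}x^{a}\big).
\end{align*}
The first right side is $O(\ve)$ in $\dot H^{-1}$, so $\n{\dot n}_{L^{6}}\lesssim\ve$. The same then holds for the second, so $\n{\ddot x}_{L^{6}}\lesssim\ve$.

Finally, $(g^{ab})^{\cdot}=2nk^{ab}+\nabla^{a}\dot x^{b}+\nabla^{b}\dot x^{a}$ is $O(\ve)$ in $L^{6}$, where the $\dot x^{a}$ are treated as scalars. Integrating at fixed $y$, we obtain $\n{g^{ab}-\delta^{ab}}_{L^{6}}\lesssim\ve$. With the bound on $\pa g$ this gives $|g^{ab}-\delta^{ab}|\lesssim\ve$. So the time interval is all of $[-1,1]$.

In the coordinates $(t,x)$,
\[
\g=-n^{2}dt^{2}+g_{ab}(dx^{a}-\dot x^{a}dt)(dx^{b}-\dot x^{b}dt),
\]
and the time derivative of a function $w$ at fixed $x$ is $\dot w-\dot x^{a}\pa_{a}w$. The estimates of the lemma follow. They persist when we compose with the inverse of the time-independent map $y\mapsto x(0,y)$, which restores the given coordinates on $\Sigma_{0}$.
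\end{proof}

\section{Smooth Approximation of Maximal Data}
\begin{proof}[Proof of Lemma \ref{lem:approx}]
By Czimek's theorem \cite[Theorem 3.1]{Cz1}, $\ve$-small maximal data extend to a maximal solution $(g,k)$ of \eqref{constraints} on $\R^{3}$ with $\n{g-\delta}_{H^{2}_{-1/2}}+\n{k}_{H^{1}_{-3/2}}\lesssim\ve$. Approximate it in these norms by pairs with $g_{\ell}-\delta,\ k_{\ell}\in C_{c}^{\infty}$ and $\tr_{g_{\ell}}k_{\ell}=0$.

We restore the constraints by the conformal method. Let $\sigma_{\ell}$ be the sum of $k_{\ell}$ and the trace-free part of $\mathcal L_{W_{\ell}}g_{\ell}$. We solve
\[
\dv_{g_{\ell}}\sigma_{\ell}=0,\qquad8\Delta_{g_{\ell}}\varphi_{\ell}=\operatorname{Scal}(g_{\ell})\varphi_{\ell}-|\sigma_{\ell}|^{2}\varphi_{\ell}^{-7}
\]
for $W_{\ell},\ \varphi_{\ell}-1\in H^{2}_{-1/2}$. The flat Laplacian and the flat conformal vector Laplacian are isomorphisms from $H^{2}_{-1/2}$ to $H^{0}_{-5/2}$; see \cite{Bar,CO}. The remaining terms have Lipschitz constant $O(\ve)$ between these spaces on the ball of radius $\ve$. Since $(g,k)$ solves the constraints, the error at $(W_{\ell},\varphi_{\ell})=(0,1)$ tends to zero in $H^{0}_{-5/2}$. The contraction principle gives solutions with $(W_{\ell},\varphi_{\ell}-1)\to0$ in $H^{2}_{-1/2}$.

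These solutions are smooth by elliptic regularity. Outside a compact set $g_{\ell}=\delta$ and $k_{\ell}=0$. Hence $W_{\ell}$, and then $\varphi_{\ell}-1$, are $O(|x|^{-1})$, with the corresponding decay of all derivatives. The data $(\varphi_{\ell}^{4}g_{\ell},\varphi_{\ell}^{-2}\sigma_{\ell})$ have the required properties.
\end{proof}

\end{document}
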